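\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{TheoremX}{Theorem}
\renewcommand{\theTheoremX}{\Alph{TheoremX}}
\newtheorem{CorollaryX}[TheoremX]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CP}{\mathcal P}
\newcommand{\CT}{\mathcal T}
\newcommand{\CW}{\mathcal W}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\HC}{\operatorname{HC}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\epsilon}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

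\title[The Interior Determines the Chaotic Dynamics]{The Interior of a Convex Domain in $\R^4$ Determines the Chaotic Part of Its Reeb Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if two smooth uniformly convex domains in $\R^4$ have symplectomorphic interiors, then the Reeb flows on their boundaries have the same ergodic measures of positive entropy, up to isomorphism of flows. The correspondence preserves Lyapunov exponents and the contact volume. In particular, the metric entropy of the volume is a symplectic invariant of the open domain. No non-degeneracy or hyperbolicity is assumed. The main ingredient is a reconstruction of homoclinic tangles from data preserved by thin symplectic cobordisms, chiefly the periods and linking numbers of closed orbits.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

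\subsection{Introduction}
This paper is about how much of the dynamics of a Reeb flow is recorded by symplectic topology. For convex domains in $\R^4$, we show that the record includes every ergodic measure of positive entropy.

\c Cineli, Ginzburg, G\"urel and Mazzucchelli, \cite{CGGM}, complementing an inequality of Fender, Lee and Sohn, \cite{FLS}, proved that the topological entropy of the Reeb flow on the boundary of a four-dimensional Liouville domain is the growth rate of its symplectic homology barcode. The barcode of a star-shaped domain depends only on its interior, and hence so does the topological entropy. The flow itself does not: Eliashberg and Hofer, \cite{EH}, constructed convex domains whose interiors are symplectomorphic while their boundaries are not. One would therefore like to know which features of the boundary dynamics can be seen from the inside.

In the non-degenerate case, the periods of closed orbits can, \cite{CFHW}. Together with marked length spectrum rigidity, this recovers a negatively curved surface from its open co-disk bundle; see \cite{BH}. Braid and link types of closed orbits have related stability properties, \cite{AM, ADMP, Hu23}. Lyapunov exponents and the entropy of the volume are quantities of another kind, since they are defined through the derivative of the flow, over which Floer theory gives no direct control. The connection with ergodic theory found in \cite{CGG} is an upper bound for barcode entropy by the entropy of a suitable measure. We are not aware of an earlier result showing, for convex domains, that the interior detects even whether the volume has positive entropy.

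On the dynamical side, the closest work is that of Florio and Leguil, \cite{FL}. They show that a period-preserving orbit equivalence between two basic sets of three-dimensional contact flows upgrades to a smooth conjugacy. Here no orbit equivalence is given. Holomorphic curves assign to a hyperbolic orbit of one flow a closed orbit of the other, but its location is unknown and it could be degenerate. Most of the proof consists in showing that hyperbolicity and transversality are nevertheless transmitted.

Several tools are borrowed. Linking numbers decrease along holomorphic curves, as in the filtration of Hutchings, \cite{Hu16}. We convert them into counts of visits to small rectangles by means of Fried's pairs of pants, \cite{Fr}. Multipliers are read off from the periods of orbits shadowing a homoclinic orbit, as in \cite{BDKL, GRH}. The direction of time is detected by a form of Milnor's triple linking number, \cite{Mi}. Finally, the passage to invariant measures uses the quadrilaterals and the Sard lemma of Buzzi, Crovisier and Sarig, \cite{BCS}.

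\subsection{Main definitions and results}
Let $W\subset\R^4$ be a compact \emph{uniformly convex} domain, i.e., one whose boundary $M$ is $C^\infty$ and positively curved. We assume that $0$ is an interior point. The radial Liouville form restricts to a contact form $\alpha$ on $M$, with Reeb flow $\varphi^t_\alpha$ and contact volume $\alpha\wedge d\alpha$. Denote by $\CE(\alpha)$ the set of ergodic invariant probability measures $\mu$ with entropy $h_\mu>0$. Every such measure has one positive Lyapunov exponent $\chi(\mu)$.

Throughout the paper, $W$ and $W'$ are \emph{uniformly convex domains in $\R^4$ with symplectomorphic interiors}, and primes mark the objects associated with $W'$.

\begin{TheoremX}\label{thm:A}
There is a bijection $\mu\mapsto\mu'$ from $\CE(\alpha)$ to $\CE(\alpha')$ with the following properties.
\begin{itemize}
\item[(i)] The measure-preserving flows $(\varphi^t_\alpha,\mu)$ and $(\varphi^t_{\alpha'},\mu')$ are isomorphic.
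\item[(ii)] We have $\chi(\mu)=\chi(\mu')$.
\item[(iii)] The measure $\mu$ is absolutely continuous if and only if $\mu'$ is. In that case the two measures are the normalized restrictions of the contact volume to invariant sets of equal volume.
\end{itemize}
\end{TheoremX}

The isomorphisms come from an identification of homoclinic tangles.

\begin{TheoremX}\label{thm:B}
Every horseshoe of $\varphi^t_\alpha$ contains a closed orbit $p$ for which $\varphi^t_{\alpha'}$ has a hyperbolic closed orbit $p'$ with the same period and the same Floquet multipliers. Moreover, there are flow-equivariant diffeomorphisms between the unstable manifolds of $p$ and $p'$, and between their stable manifolds, which restrict to one and the same bijection between the sets of transverse homoclinic points.
\end{TheoremX}

The \emph{Pesin region} is the set of points with a positive Lyapunov exponent. Up to a null set, it is a countable union of ergodic components of positive volume and positive entropy. By Pesin's formula it carries all of the entropy of the volume; see \cite{BP}. Thus Theorem \ref{thm:A} has the following consequence.

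\begin{CorollaryX}\label{cor:C}
The restrictions of $\varphi^t_\alpha$ and $\varphi^t_{\alpha'}$ to their Pesin regions are conjugate by a volume-preserving measurable isomorphism. In particular, the volume of the Pesin region and the metric entropy of the contact volume depend only on the symplectomorphism type of the interior of $W$.
\end{CorollaryX}

For the same reason, the interior determines the function
$$
t\mapsto\sup\{h_\mu-t\chi(\mu)\mid \mu\in\CE(\alpha)\}.
$$
When $\CE(\alpha)\neq\emptyset$, its value at $t=0$ is the topological entropy, which is the invariant provided by \cite{CGGM}.

\begin{Remark}
Convexity enters only through Theorem \ref{thm:section}, and we do not treat general star-shaped domains. The proof uses more of Floer theory than the barcode, and we do not claim that the barcode alone determines these invariants.
\end{Remark}

Section \ref{sec:prelim} collects the dynamical tools. In Section \ref{sec:linking} we state the Linking Theorem, which contains all of the symplectic input, and draw its first consequences. Theorems \ref{thm:B} and \ref{thm:A} are deduced from it in Sections \ref{sec:B} and \ref{sec:A}. Its proof is in Section \ref{sec:pf-linking}.

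\section{Preliminaries, conventions, and notation}\label{sec:prelim}

\subsection{Closed orbits and linking numbers}
Closed orbits are unparametrized and may be iterated. The period of $\gamma$ is denoted by $T(\gamma)$. A \emph{systole} is a closed orbit of least period. A \emph{saddle} is a simple hyperbolic closed orbit which is not a systole. A \emph{cycle} is a finite integer combination of closed orbits.

\begin{Theorem}[\cite{AEK}; see also {\cite[Prop.\ 2.8]{FH}}]\label{thm:section}
Every systole $B$ bounds a disk-like global surface of section $D$, which can be chosen so that the return map $f$ and the return time $\tau>0$ are smooth on the closed disk. Furthermore, a symplectomorphism of $\R^4$ sends $W$ into the cylinder $\{\pi|z_1|^2\le T(B)\}$.
\end{Theorem}

The map $f$ preserves the area form $d\alpha$. We identify a closed orbit $w$ disjoint from $B$ with a periodic orbit of $f$, which has $n(w)=\lk(w,B)$ points counted with multiplicity.

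For a simple orbit $\gamma$, let $\lk(\gamma,\gamma)\in\R$ be the rotation number of the linearized flow in the Seifert framing. Extending bilinearly to iterates, we obtain a function $\lk$ on all pairs of closed orbits. It is continuous under $C^\infty$-convergence of the orbits and of the contact form. Indeed, two nearby strands wind around each other approximately as the linearized flow prescribes.

\subsection{Hyperbolic dynamics of the return map}
A \emph{horseshoe} of $f$ is an infinite, totally disconnected, transitive, locally maximal hyperbolic set $K$ in the interior of $D$. Horseshoes of the flow are understood as suspensions of these. A point of $K$ is \emph{inner} if $K$ accumulates on it from both sides along both of its local invariant manifolds. The other points of $K$ lie on the invariant manifolds of finitely many periodic orbits. Also, $K$ is covered by finitely many disjoint, arbitrarily small, filled rectangles with stable and unstable sides and with corners in $K$. See \cite{PT} for these facts.

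A saddle $p$ is \emph{two-sided} if all four of its branches contain transverse homoclinic points or, equivalently, if it is an inner orbit of some horseshoe. Its transverse homoclinic points are then also inner points of horseshoes. Their closure is the homoclinic class $\HC(p)$.

The \emph{web} of $p$ is the union $\CW=\CW^u\cup\CW^s$ of the unstable and stable manifolds of the orbit. A \emph{quadrilateral} is an open Jordan domain, with closure disjoint from $p$, bounded by four arcs of $\CW$ which are alternately stable and unstable and are transverse at the corners. A point is \emph{enclosed} if it lies in arbitrarily small quadrilaterals. We use the following results, which apply after extending $f$ to a $C^\infty$-diffeomorphism of the sphere.

\begin{itemize}
\item[(H1)] Every ergodic measure $\mu$ of positive entropy is homoclinically related to a two-sided saddle, unique up to homoclinic relation. It is related to $p$ if and only if it is supported in $\HC(p)$; \cite[Thms.\ 1 and 2]{BCS}.
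\item[(H2)] In that case, for $\mu$-almost every $x$, the Pesin manifolds $\CW^s_\loc(x)$ and $\CW^u_\loc(x)$ are $C^1$-limits, from both sides, of arcs of $\CW^s$ and $\CW^u$, respectively. In particular, $x$ is enclosed; see \cite[Prop.\ 2.19]{BCS}. (Only countably many leaves through a Pesin block are isolated on one side, and each has measure zero. The inclination lemma provides the arcs.)
\item[(H3)] The local stable leaves of a horseshoe which are tangent to a given compact $C^\infty$-arc form a closed set of transverse dimension zero. Hence this set is nowhere dense among these leaves; \cite[Sect.\ 4]{BCS}.
\end{itemize}

The next lemma is a form of the construction in \cite{Fr}.

\begin{Lemma}\label{lem:Fried}
Every small filled rectangle with stable and unstable sides and with corners in a horseshoe $K$ is approximated by rectangles $Q$ of the same kind with the following property. There is a cycle $c_Q$ made of three saddles in $K$, whose invariant manifolds contain $\partial Q$, such that
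\begin{equation}\label{eq:Fried}
\#(w\cap Q)=\lk(w,c_Q)
\end{equation}
for every closed orbit $w$ disjoint from $c_Q$. The saddles can be chosen outside any given proper closed invariant subset of $K$.
\end{Lemma}

\begin{proof}
Take periodic points $x,y\in K$ near two opposite corners, outside the given subset, and a large common period $m$. By shadowing, there are points $z_1,z_2\in K$ interchanged by $f^m$, such that $z_1$ follows $x$ and $z_2$ follows $y$ for $m$ steps. Join $x$ to $z_1$ by a path $\beta_1$ running along $\CW^s_\loc(x)$ and then along $\CW^u_\loc(z_1)$. Join $y$ to $z_2$ by $\beta_2$ in the same way.

After cancellation, $\beta_1-f^m\beta_1+\beta_2-f^m\beta_2$ is the boundary of the rectangle $Q$ cut out by the stable leaves of $x,y$ and the unstable leaves of $z_1,z_2$. Flowing $\beta_1$ and $\beta_2$ through $m$ returns gives two bands. Together with $Q$, they form a chain bounded by the orbit of $z_1$ minus the $m$-step orbits of $x$ and $y$. Let $c_Q$ be this boundary, with the sign for which the flow crosses $Q$ positively. The bands lie in invariant manifolds of the three saddles, so no other closed orbit meets them.
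\end{proof}

We call $Q$ a \emph{Fried rectangle}, and say that it \emph{avoids} an orbit if both $Q$ and $c_Q$ are disjoint from it. An inner point of a horseshoe is interior to arbitrarily small Fried rectangles.

\subsection{Coordinates on a tangle}
Let $p$ be a saddle with $n(p)=k$ and multiplier $\lambda$, $|\lambda|>1$. We also write $p$ for a chosen point of this orbit. Parametrize the invariant manifolds of that point by smooth maps $\xi^u,\xi^s\colon\R\to D$ with
$$
f^k\xi^u(u)=\xi^u(\lambda u),\qquad f^k\xi^s(s)=\xi^s(s/\lambda),\qquad d\alpha\big(\dot\xi^u(0),\dot\xi^s(0)\big)=1.
$$
The \emph{tangle} $\CT$ is the set of triples $\zeta=(u,s,m)$, with $us\ne0$ and $m\in\Z$, such that $f^m\xi^u(u)=\xi^s(s)$ is a transverse homoclinic point. Consider the loop which goes from $p$ to $\xi^u(u)$ along $\xi^u$, follows the flow through $m$ returns, and comes back along $\xi^s$. Let $A(\zeta)$ be the integral of $\alpha$ over this loop.

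The triples $(u/\lambda,s,m+k)$ and $(u,s/\lambda,m+k)$ represent the same homoclinic orbit as $\zeta$, and we denote this orbit by $\zeta$ too. Both have action $A(\zeta)+T(p)$, since $d\alpha$ vanishes on flow-invariant surfaces.

For large $a_i$, let $y(\zeta_1,a_1,\dots,\zeta_r,a_r)$ be the unique periodic orbit which shadows $\zeta_1$ for $m_1$ steps, makes $a_1$ turns around $p$, shadows $\zeta_2$, and so on. For fixed $\zeta_i$ these orbits lie in one horseshoe, and thus all but finitely many are two-sided saddles.

\begin{Lemma}\label{lem:period}
As $\min a_i\to\infty$, with indices taken modulo $r$, the period of this orbit is
$$
\sum_i\Big(A(\zeta_i)+a_iT(p)-s_iu_{i+1}\lambda^{-a_i}\big(1+o(1)\big)\Big).
$$
\end{Lemma}

\begin{proof}
Absorb half of the $a_i$ turns into each of the two adjacent triples. Then $a_i=0$, and $s_i$ and $u_{i+1}$ are small and comparable. Let $z_i$ be the point of the orbit at the junction of $\zeta_i$ and $\zeta_{i+1}$.

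Join $\xi^u(u_{i+1})$ to $z_i$ by a stable arc followed by an unstable arc, and flow this path through $m_{i+1}$ returns. As in Lemma \ref{lem:Fried}, the orbit minus the loops defining the $A(\zeta_i)$ bounds these bands together with one rectangle for each $i$. This rectangle has opposite corners $p$ and $z_i$, and its sides are asymptotic to $s_i\dot\xi^s(0)$ and $u_{i+1}\dot\xi^u(0)$, in this order. Its signed area is $-s_iu_{i+1}(1+o(1))$, and $d\alpha$ vanishes on the bands. Now apply Stokes' formula.
\end{proof}

\section{Linking numbers}\label{sec:linking}

\subsection{The Linking Theorem}

\begin{Theorem}[Linking Theorem]\label{thm:link}
There are systoles $B$ and $B'$, a map $\iota$ from the saddles of $\alpha$ to the closed orbits of $\alpha'$, and a map $\kappa$ from the saddles of $\alpha'$ to the closed orbits of $\alpha$, with the following properties. Call $(B,B')$, $(\gamma,\iota\gamma)$ and $(\kappa\gamma',\gamma')$ \emph{pairs}.
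\begin{itemize}
\item[(L1)] The two orbits in a pair have the same period.
\item[(L2)] For two pairs, $\lk(\gamma_1,\gamma_2)=\lk(\gamma_1',\gamma_2')$ provided that $\gamma_1\cap\gamma_2=\emptyset$ or $\gamma_1'\cap\gamma_2'=\emptyset$.
\item[(L3)] Let $(\gamma_i,\gamma_i')$, $0\le i\le l$, be pairs, the first being $(B,B')$, and let $v\in\Z^{l+1}$. Let $\CP_v$ be the set of closed orbits $w$ with $\lk(w,\gamma_i)=v_i$ for all $i$, and define $\CP'_v$ similarly. Assume that all orbits in these two sets are simple and longer than every $\gamma_i$. Then the fixed point index of $f^{v_0}$ on $\CP_v$ equals that of $(f')^{v_0}$ on $\CP_v'$.
\item[(L4)] Let $\gamma_1,\dots,\gamma_l$ be saddles such that the orbits $\iota\gamma_i$ are simple and distinct. Then there are a region $X\subset\R^4$, bounded by copies of $M$ and $M'$, and pairwise disjoint immersed annuli in $X$ joining $\gamma_i$ to $\iota\gamma_i$ as oriented curves.
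\end{itemize}
\end{Theorem}

From now on, $D$ and $D'$ are bounded by these systoles. We extend $\iota$ and $\kappa$ linearly to cycles of saddles. By (L2) and \eqref{eq:Fried}, a saddle $w$ satisfies $n(\iota w)=n(w)$ and
\begin{equation}\label{eq:count}
\#(\iota w\cap Q')=\lk(w,\kappa c_{Q'})
\end{equation}
for every Fried rectangle $Q'\subset D'$ with $c_{Q'}$ disjoint from $\iota w$. This is how we will locate $\iota w$. Properties (L1)--(L3) are symmetric in $W$ and $W'$, and so are all statements derived from them.

\subsection{Matched saddles}

\begin{Lemma}\label{lem:inj}
Let $p$ be a two-sided saddle. Then $\iota p$ is simple, and it is disjoint from $\gamma'$ for every pair $(\gamma,\gamma')$ with $\gamma\cap p=\emptyset$. If $\iota p$ is a saddle, then $\kappa\iota p=p$.
\end{Lemma}

\begin{proof}
Take a small Fried rectangle $Q$ around one point of $p$, avoiding $\gamma$ and with $c_Q$ disjoint from $p$. Then $\lk(\iota p,\iota c_Q)=1$ and $\lk(\gamma',\iota c_Q)=0$. Hence $\iota p$ and $\gamma'$ do not cover the same orbit. In particular, $\iota p$ is disjoint from $\iota c_Q$. It links this cycle once and is therefore simple.

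Finally, if $c_Q$ is disjoint from $\kappa\iota p$, then $\lk(\kappa\iota p,c_Q)=\lk(\iota p,\iota c_Q)=1$. Thus $\kappa\iota p$ meets arbitrarily small neighborhoods of $p$, and it has the same period.
\end{proof}

We say that $(p,p')$ is \emph{matched} if both orbits are two-sided saddles and $p'=\iota p$ or, equivalently, $p=\kappa p'$. A matched pair is \emph{good} if in addition $\lambda=\lambda'$. Fix a matched pair.

Let $Z$ be a finite multiset of homoclinic orbits of $p$, not necessarily transverse. We say that simple closed orbits $w_j$ with $n(w_j)\to\infty$ \emph{converge to $Z$} if their counting measures on $D\setminus p$ converge vaguely to that of $Z$. For a cycle $c$ disjoint from $p$ with $\lk(p,c)=0$, define $\lk(Z,c)$ by closing up long segments of the orbits near $p$. Then $\lk(w_j,c)=\lk(Z,c)$ for large $j$.

\begin{Lemma}\label{lem:detect}
If two multisets have equally many points in every Fried rectangle avoiding $p$, then they have the same cardinality and the same transverse members.
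\end{Lemma}

\begin{proof}
A transverse homoclinic point is interior to arbitrarily small Fried rectangles, which detect its multiplicity. Next, take a fundamental domain $\Delta$ of $\CW^u\setminus p$ close to $p$, whose endpoints are transverse homoclinic points not in the multisets. Its closure has arbitrarily thin neighborhoods consisting of one or two Fried rectangles. Every member of the multisets meets a thin enough such neighborhood exactly once.
\end{proof}

\begin{Lemma}\label{lem:limit}
If two-sided saddles $w_j$ converge to $Z$, then a subsequence of $\iota w_j$ converges to a non-empty finite multiset $Z'$ of homoclinic orbits of $p'$. For Fried rectangles $Q$ and $Q'$ avoiding $p$ and $p'$,
\begin{equation}\label{eq:Z}
\#(Z'\cap Q')=\lk(Z,\kappa c_{Q'}),\qquad \#(Z\cap Q)=\lk(Z',\iota c_Q).
\end{equation}
\end{Lemma}

\begin{proof}
The orbits $\iota w_j$ are simple and their periods go to infinity. Hence \eqref{eq:count} applies to any fixed $Q'$ for large $j$. For a small $Q'$ around one point of $p'$ we have $\lk(p,\kappa c_{Q'})=1$, and so $\#(\iota w_j\cap Q')=n(w_j)/k+O(1)$. Thus $\iota w_j$ has boundedly many points outside any fixed neighborhood of the orbit $p'$.

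A small such neighborhood isolates $p'$. Therefore the points outside of it exist, and they subconverge to points of finitely many homoclinic orbits. The identities \eqref{eq:Z} are limits of (L2). Lemma \ref{lem:inj} guarantees that the cycles in them are disjoint from $p$ and $p'$.
\end{proof}

\begin{Lemma}\label{lem:single}
Let $\zeta=(u,s,m)\in\CT$. Assume that some limit $Z'$ of the orbits $\iota y(\zeta,a)$ consists of transverse homoclinic orbits. Then there is $\zeta'=(u',s',m)\in\CT'$ such that $\iota y(\zeta,a)=y(\zeta',a)$ for all large $a$. Moreover,
\begin{equation}\label{eq:single}
\lambda=\lambda',\qquad A(\zeta)=A(\zeta'),\qquad us=u's'.
\end{equation}
\end{Lemma}

\begin{proof}
For each $\zeta_i'\in Z'$, apply Lemma \ref{lem:limit} in the opposite direction to the orbits $y(\zeta'_i,a)$. This gives a non-empty multiset $Z_i$. By \eqref{eq:Z},
$$
\#(\zeta\cap Q)=\sum_i\lk(\zeta_i',\iota c_Q)=\sum_i\#(Z_i\cap Q).
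$$
By Lemma \ref{lem:detect}, $\sum|Z_i|=1$, and so $Z'=\{\zeta'\}$. The same lemma and \eqref{eq:Z} show that there is no other limit. Represent $\zeta'$ by a triple with the given $m$, which is possible because $\iota$ preserves $n$. Uniqueness of shadowing gives $\iota y(\zeta,a)=y(\zeta',a)$. Now \eqref{eq:single} follows from (L1) and Lemma \ref{lem:period}.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

\subsection{Existence of good pairs}
So far we do not know that $\iota p$ is ever hyperbolic.

\begin{Proposition}\label{prop:exist}
Every horseshoe $K_0$ of $f$ contains infinitely many saddles belonging to good pairs.
\end{Proposition}

\begin{proof}
It suffices to find one, since we can pass to a smaller horseshoe. There are three steps.

\step{Step 1: A linking condition which detects a horseshoe.}
Choose a horseshoe $K\subsetneq K_0$ consisting of inner points of $K_0$ and containing no systole. Choose two periodic orbits $q_1,q_2$ in $K$ and a heteroclinic cycle in $K$ joining them. Orient the unstable bundle continuously over $K$.

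Cover $K$ by disjoint Fried rectangles $Q_i$ lying in an isolating neighborhood of $K$, with cycles in $K_0\setminus K$. Take them so small that:
\begin{itemize}
\item on each $K\cap Q_i$, the derivative of $f$ either preserves or reverses the orientation throughout;
\item no $Q_i$ meets both $q_1$ and $q_2$;
\item $Q_1$ misses $q_1\cup q_2$ and contains exactly one point of the heteroclinic cycle.
\end{itemize}
Let $\gamma_0=B$, let $\gamma_1,\dots,\gamma_l$ be the saddles in the cycles $c_{Q_i}$, and let $\gamma_i'$ be their partners. The \emph{vector} of a closed orbit is the list of its linking numbers with the $\gamma_i$, or with the $\gamma'_i$. Set
$$
\eta=\lk\Big(\cdot\,,B-\sum c_{Q_i}\Big),\qquad \eta'=\lk\Big(\cdot\,,B'-\sum\iota c_{Q_i}\Big).
$$
If $w$ is disjoint from the $\gamma_i$, then $\eta(w)$ is the number of points of $w$ outside $\bigcup Q_i$. Hence
\begin{equation}\label{eq:gap}
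\eta(w)=0\iff w\subset K.
\end{equation}

Consider the orbits shadowing the heteroclinic cycle with $a$ turns around $q_1$ and $b$ turns around $q_2$. For large $a$ and $b$ their vectors are $v=v^0+av^1+bv^2$, where $v^0,v^1,v^2$ are linearly independent. Thus infinitely many of these vectors lie outside any given finite union of planes through the origin, and no two are proportional.

Discard the multiples of the vectors of the $\gamma_i$ and $\gamma_i'$. For the remaining $v$, every orbit in $\CP_v$ or $\CP_v'$ links $c_{Q_1}$ or $\iota c_{Q_1}$ once and is therefore simple. By \eqref{eq:gap}, the orbits in $\CP_v$ lie in $K$. They visit each $Q_i$ equally often, so they have the same index $\pm1$. By (L3), the index of $\CP'_v$ is non-zero.

\step{Step 2: A horseshoe of $f'$ on which $\eta'$ vanishes.}
Blow up $D'$ at the interior points of the orbits $\gamma_i'$. The mapping torus $N$ of the resulting diffeomorphism is the exterior of the link $\bigcup\gamma_i'$. Let $\Phi$ be the Nielsen--Thurston normal form of this diffeomorphism.

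For each $v$ as above, some Nielsen class with vector $v$ is essential. Hence $\Phi$ has a closed orbit with vector $v$. The orbits of $\Phi$ in the periodic pieces, the reducing annuli and the boundary have vectors in finitely many planes. So a pseudo-Anosov piece contains infinitely many closed orbits with $\eta'=0$ and with pairwise non-proportional vectors. Two of them pass through the same rectangle of a Markov partition, and define elements $g_1,g_2\in\pi_1(N)$.

The pseudo-Anosov piece suspends to a hyperbolic piece of the geometric decomposition of $N$. Thus $\pi_1(N)$ is relatively hyperbolic, \cite{AFW}, and $g_1,g_2$ are independent loxodromic elements. Replacing them by high powers, we may assume that they freely generate a subgroup $G$ which is \emph{stable}, \cite{ADT}. In particular, a bi-infinite quasi-geodesic which stays within finite distance of $G$ stays within a distance depending only on its quasi-geodesic constants.

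By the Markov property, every positive word in $g_1,g_2$ is represented by a closed orbit of $\Phi$ in the interior of the pseudo-Anosov piece. Its Nielsen class is essential, \cite{JG}, and so the word is also represented by a closed orbit of $f'$. The lifts of the suspension orbits of $f'$ to the universal cover of $N$ are uniform quasi-geodesics, because the time coordinate grows along them at unit speed.

It follows that the closed orbits just found lift to closed orbits in one compact subset of the cover $N_G$ with fundamental group $G$. They represent exponentially many free homotopy classes. Therefore the lifted map has a compact invariant set of positive entropy. By Katok's theorem, \cite[Thm.\ S.5.9]{KH}, whose proof is local near such a set, the lifted map has a horseshoe. The class $\eta'$ vanishes on $G$, and hence on all closed orbits in this horseshoe.

\step{Step 3: Conclusion.}
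Projecting to $D'$, we obtain infinitely many two-sided saddles $p'$ with $\eta'(p')=0$. Each has a transverse homoclinic orbit $\zeta'$ with $\eta'(y(\zeta',a))=0$ for infinitely many $a$.

By Lemma \ref{lem:inj}, $\kappa$ sends only finitely many two-sided saddles to the $\gamma_i$. So we can choose $p'$ such that, by (L2) and \eqref{eq:gap}, $p=\kappa p'$ and infinitely many of the orbits $\kappa y(\zeta',a)$ lie in $K$. Then $(p,p')$ is matched. A limit of these orbits lies in $K$ and thus consists of transverse homoclinic orbits. By Lemma \ref{lem:single}, $\lambda=\lambda'$.
\end{proof}

\subsection{Transversality}

\begin{Proposition}\label{prop:transv}
For a good pair $(p,p')$, the assumption of Lemma \ref{lem:single} holds for every $\zeta\in\CT$.
\end{Proposition}

\begin{proof}
The idea is that a tangency would lower the multipliers of other good pairs. Suppose that a limit $Z'$ has a non-transverse member. By Proposition \ref{prop:exist}, there are good pairs $(w_j,w_j')$ with $w_j\neq p$ contained in the $1/j$-neighborhood of $p\cup\zeta$. Let $n_j=n(w_j)$, and let $r_j\geq 1$ be the number of excursions of $w_j$ along $\zeta$.

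Near $p$ and $p'$ we use $C^1$-linearizing charts, which exist for saddles on surfaces. Since $\zeta$ is transverse, there is $c>0$ such that
\begin{equation}\label{eq:mult}
|\lambda(w_j)|\ge|\lambda|^{n_j/k}c^{r_j}.
\end{equation}

In any fixed neighborhood of $p\cup\zeta$, the orbit $w_j$ is eventually homologous to $r_j$ loops along $\zeta$ plus $n_j/k+O(r_j)$ copies of $p$. By \eqref{eq:count}, $w_j'$ has $O(r_j)$ points outside any fixed neighborhood of $p'$. Furthermore,
$$
\#(w_j'\cap Q')=r_j\,\#(Z'\cap Q')
$$
for each Fried rectangle $Q'$ avoiding $p'$ and all large $j$.

Let $\Pi$ be a vague limit on $D'\setminus p'$ of the counting measures of $w_j'$ divided by $r_j$. It is invariant, and finite outside every neighborhood of $p'$. Take $\Delta$ as in the proof of Lemma \ref{lem:detect}, for $p'$ and $Z'$. The rectangles used there show that $\Pi(\bar\Delta)\ge|Z'|$, while the countably many transverse homoclinic points in $\bar\Delta$ have total mass at most $|Z'|-1$. The iterates of $\Delta$ are disjoint, so $\Pi$-almost every point of $\bar\Delta$ has only finitely many iterates away from $p'$, i.e., it is homoclinic. Hence there is a compact set $S\subset\Delta$ of homoclinic tangencies, with bounded transition time, such that $\theta=\Pi(S)>0$.

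At a tangency, the transition matrix $E$ has vanishing unstable-to-unstable entry. Therefore the product
$$
\operatorname{diag}(\lambda^a,\lambda^{-a})\,E\,\operatorname{diag}(\lambda^a,\lambda^{-a})
$$
is bounded independently of $a$. In other words, along orbit segments of length $2ak$ centered on $S$, the derivative is bounded by a constant $C_0$ independent of $a$.

Fix $a$. For large $j$, the orbit $w'_j$ contains $\lceil\theta r_j/2\rceil$ disjoint segments of this length along which the derivative is at most $2C_0$. In a suitable norm, each remaining step contributes at most $|\lambda|^{1/k}$, except for $O(r_j)$ steps outside the chart. Thus
$$
|\lambda(w_j')|\le|\lambda|^{n_j/k}\big(C|\lambda|^{-a\theta}\big)^{r_j},
$$
with $C$ independent of $a$. For large $a$ this contradicts \eqref{eq:mult}, since $\lambda(w_j)=\lambda(w_j')$.
\end{proof}

By symmetry, $\zeta\mapsto\zeta'$ is a bijection between the transverse homoclinic orbits of $p$ and those of $p'$.

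\subsection{Equality of the tangles}

\begin{Proposition}\label{prop:tangle}
For a good pair, the parametrizations can be chosen so that $\CT=\CT'$ and the action functions on $\CT$ and $\CT'$ agree.
\end{Proposition}

\begin{proof}
We claim that for distinct transverse homoclinic orbits $\zeta_1,\zeta_2$,
\begin{equation}\label{eq:cross}
s_1u_2\in s_1'u_2'\,\lambda^{\Z}.
\end{equation}
Granting this, \eqref{eq:single} shows that $u'/u$ modulo $\lambda^\Z$ does not depend on $\zeta$. Rescale the two parametrizations at $p'$ by reciprocal factors to make it equal to $1$. Passing from $(u',s',m)$ to $(\lambda u',s'/\lambda,m)$ changes neither the orbit nor the action. So we may take $u'=u$, and then $s'=s$. It remains to prove \eqref{eq:cross}. Assume that it fails.

\step{Step 1: The order of the excursions is reversed.}
Let $w_{a,b}=y(\zeta_1,a,\zeta_2,b)$, where $a\to\infty$ and $b=2a+O(1)$. By Lemmas \ref{lem:detect} and \ref{lem:limit}, $\iota w_{a,b}$ converges to $\{\zeta_1',\zeta_2'\}$. Hence $\iota w_{a,b}=y(\zeta_1',a',\zeta_2',b')$, where $a'+b'=a+b$ and $a',b'\to\infty$. By (L1) and Lemma \ref{lem:period},
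$$
s_1u_2\lambda^{-a}=s_1'u_2'\lambda^{-a'}\big(1+o(1)\big)+s_2'u_1'\lambda^{-b'}\big(1+o(1)\big).
$$
Thus $\min(a',b')\le a+O(1)$, and the other exponent is at least $2a-O(1)$. One term on the right dominates. Since \eqref{eq:cross} fails, it is the second. Therefore, for all large $a$,
\begin{equation}\label{eq:flip}
b'=a+e
\end{equation}
with a fixed integer $e$.

\step{Step 2: A triple linking obstruction.}
Periods and linking numbers do not change under time reversal, so here we need (L4). Take a horseshoe $K$ with $p$ as an inner orbit and containing neither $\zeta_1$ nor $\zeta_2$. For $i=1,2$, take a Fried rectangle $Q_i$ which avoids $p$, is disjoint from $K$, and meets $\zeta_1\cup\zeta_2$ in a single point lying on $\zeta_i$. Set $c_2=c_{Q_2}-c_{Q_1}$. Then take a Fried rectangle $Q_0$ around one point of $p$, avoiding the components of $c_2$ and with $c_1=c_{Q_0}$ in $K\setminus p$. By \eqref{eq:Fried}, each component of one of the cycles $c_1,c_2$ has zero linking number with the other cycle.

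Let $\theta_i=\lk(\cdot,c_i)\bmod3$. Then $\theta_1(p)=1$, $\theta_2(p)=0$, $\theta_2(\zeta_2)=1$ and $\theta_2(\zeta_1)=-1$. Choose large $a$ and $b$ so that both classes vanish on $w_{a,b}$, and hence on $w_{a+1,b-1}$.

By Lemma \ref{lem:inj}, (L4) applies to these two orbits and the components of $c_1$ and $c_2$. Make the annuli generic, and let $X_0\subset X$ be the complement of those belonging to $c_1$ and $c_2$. The classes $\theta_i$ extend to $X_0$ and restrict to $\lk(\cdot,\iota c_i)$ on $M'$. By Alexander duality, $H_2(X_0;\Z/3)$ is generated by the peripheral tori of the link in $M$ and by the tori around the double points of the annuli. On each of these tori one of the classes $\theta_i$ vanishes. Therefore $\theta_1\cup\theta_2=0$, and $(\theta_1,\theta_2)$ lifts to a homomorphism $\rho$ from $\pi_1(X_0)$ to the Heisenberg group over $\Z/3$.

The values of $\rho$ on our two orbits lie in the center $\Z/3$. Because of the remaining two annuli, they equal its values on the images of these orbits under $\iota$. Up to conjugacy, $w_{a,b}$ is the word $\zeta_1p^a\zeta_2p^b$. Hence, in additive notation for the center,
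$$
\rho(w_{a+1,b-1})-\rho(w_{a,b})=\rho([p,\zeta_2])=1.
$$
By \eqref{eq:flip}, in $M'$ the exponents change from $(a',b')$ to $(a'-1,b'+1)$. The same difference therefore equals $-\rho([p',\zeta_2'])=-1$. This is impossible in $\Z/3$.
\end{proof}

To deduce Theorem \ref{thm:B}, flow the point $\xi^u(u)$ for time $-\int_0^u(\xi^u)^*\alpha$, and likewise for $\xi^s$. The resulting curves are Legendrian, so they are the strong unstable and stable manifolds of the point $p$. The flight time between the points with parameters $u$ and $s$ is exactly $A(u,s,m)$. Identify these curves with their counterparts at $p'$ by means of the parameters, and extend the identifications by the flows. By Propositions \ref{prop:exist} and \ref{prop:tangle}, this gives the required diffeomorphisms. \hfill\qed

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}
Measures in $\CE(\alpha)$ correspond to ergodic measures of positive entropy of $f$, and we work with the latter. The proof has six steps. In the first five, we fix a good pair $(p,p')$ with $\CT=\CT'$.

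\step{Step 1: A map between the webs.}
Equating parameters defines equivariant maps $h^u\colon\CW^u\to\CW'^u$ and $h^s\colon\CW^s\to\CW'^s$. They are diffeomorphisms on the leaves, and they induce the same bijection between the transverse homoclinic points. We need to show that they also respect tangencies.

Choose short unstable arcs $I_\pm$ which cross the two branches of $\CW^s_\loc(p)$ transversally, and whose backward iterates approach $p$ from both sides. For a homoclinic point $\xi^u(u)$, or for $u=0$, let $\sigma_u$ be the stable arc through $\xi^u(u)$ ending at its first transverse intersections with $I_+\cup I_-$, when these exist. Define $\sigma'_u$ using $h^u(I_\pm)$. Then $h^s(\sigma_u)=\sigma'_u$.

Start with $u=0$ and repeatedly pull the endpoints of $\sigma_u$ back into a very small neighborhood of $p$ in $\CW^u_\loc(p)$. This generates a set $U$ of parameters, which is the same for $f$ and $f'$. By the Birkhoff--Smale construction, the arcs $\sigma_u$, $u\in U$, are dense among the local stable leaves of a horseshoe and accumulate on $\sigma_0$ from both sides. The same holds for the arcs $\sigma'_u$. The linearizing affine structures on the stable leaves of a horseshoe vary continuously, and $h^s$ is affine. Hence $h^s|_{\sigma_u}\to h^s|_{\sigma_0}$ as $u\to0$ in $U$.

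Let $C'$ be a maximal arc, possibly a point, shared by a stable and an unstable leaf of $\CW'$. After iterating, we may assume that it is interior to $\sigma_0'$. Just beyond an endpoint $x'$ of $C'$, the unstable leaf leaves $\sigma_0'$ and so crosses nearby stable leaves of the horseshoe. By (H3), $x'$ is a limit along the unstable leaf of transverse intersections with arcs $\sigma'_u$, where $u\in U$ and $u\to0$. Therefore $(h^u)^{-1}(x')=(h^s)^{-1}(x')$. The arc $(h^u)^{-1}(C')$ has no transverse intersection with any $\sigma_u$, $u\ne0$. By (H3) again, it stays in $\sigma_0$.

By symmetry, $h^u$ and $h^s$ thus induce the same bijection between the shared arcs, and they agree at the endpoints. Set $h=h^u$ on $\CW^u$ and $h=h^s$ on $\CW^s\setminus\CW^u$. Then $h\colon\CW\to\CW'$ is an equivariant bijection and a homeomorphism on every leaf. It agrees with $h^s$ at all limits of transverse homoclinic points along a stable leaf.

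\step{Step 2: Two consequences of planarity.}
Let $\Gamma\subset D\times D'$ be the closure of the graph of $h$.

\smallskip
(a) \emph{Let $R$ be a quadrilateral, and let $x\in R$ and $y\notin\bar R$ lie on the same unstable leaf. Then the Jordan curve $h(\partial R)$ separates $h(x)$ from $h(y)$.}

Since $p$ is two-sided, every compact arc of a leaf is a $C^1$-limit of arcs of $\CW$ from both sides. So there are quadrilaterals $R_-\Subset R\Subset R_+$ close to $R$, with $x\in R_-$ and $y\notin\bar R_+$. Near a corner, an unstable arc joins $\partial R_-$ to $\partial R_+$ and meets $\partial R$ once, transversally. Its image has the same property. Hence $h(\partial R_-)$ and $h(\partial R_+)$ lie on opposite sides of $h(\partial R)$. The given leaf joins $x$ to $\partial R_-$ and $y$ to $\partial R_+$ without meeting $\partial R$. This proves (a).

\smallskip
(b) \emph{Let $(x,x')\in\Gamma$, where $x\notin\CW$ and $x'\notin\CW'$ are enclosed. Then $(x,x')$ is the only point of $\Gamma$ over $x$, and the only one over $x'$.}

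Suppose that $(y,x')\in\Gamma$ with $y\ne x$. Choose a quadrilateral $R\ni x$ with $y\notin\bar R$, and then a quadrilateral $R'\ni x'$ with closure disjoint from $h(\partial R)$. There are two points of $\CW$, one in $R$ and one outside $\bar R$, whose images lie in $R'$. Every leaf of $\CW'$ contains a point of $p'$ and therefore leaves $R'$. So the two images are joined by a path in $\bar R'$ made of finitely many arcs of $\CW'$. Its preimage is a path from $R$ to the complement of $\bar R$ which misses $\partial R$. This is absurd. The other assertion is symmetric.

\step{Step 3: Isomorphism of the return maps.}
Let $\mu$ be an ergodic measure of positive entropy related to $p$. Let $\Gamma_0\subset\Gamma$ be the closure of the graph of $h$ over the transverse homoclinic points. This set is compact and invariant, and it projects onto $\HC(p)$. Thus $\mu$ lifts to an ergodic measure $\hat\mu$ on $\Gamma_0$. Let $\mu'$ be its second marginal.

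Suppose that a fiber of $\Gamma_0$ over $x'$ contains $k+1$ enclosed points. Two of the corresponding points of $\Gamma_0$ are limits of points of the graph over the same unstable leaf. By (a), $x'\in h(\partial R)$ for some quadrilateral $R$. The set $\CW'\setminus p'$ is null for every invariant probability measure, by Poincar\'e recurrence. So, by (H2), the projection from $\hat\mu$ to $\mu'$ is almost everywhere finite-to-one. Consequently,
$$
h_{\mu'}=h_{\hat\mu}\ge h_\mu>0.
$$

By (H1), $\mu'$ is related to $p'$. By (H2) and (b), $\hat\mu$ is carried by the graph of an isomorphism from $(f,\mu)$ to $(f',\mu')$, which we again denote by $h$. Moreover, $h|_{\CW}$ has limit $h(x)$ at almost every $x$, and the lift $\hat\mu$ is unique. By symmetry, $\mu\mapsto\mu'$ is a bijection between the ergodic measures of positive entropy related to $p$ and those related to $p'$.

\step{Step 4: Exponents and return times.}
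Let $x$ be typical, and let $x^+$ be a transverse intersection of $\CW^s_\loc(x)$ with an arc $I\subset\CW^u$, close enough to $x$. We claim that
\begin{equation}\label{eq:stable}
h(x^+)\in\CW^s_\loc(h(x)).
\end{equation}
Approximate the segment from $x$ to $x^+$ by arcs of $\CW^s$ ending on $I$. Their images lie in a small neighborhood of $h(x)$, and the endpoints of the images converge to $h(x)$ and $h(x^+)$. The images cannot cross the arcs of $\CW'^s$ which approximate $\CW^s_\loc(h(x))$ from both sides. This proves \eqref{eq:stable}. The same holds with stable and unstable interchanged.

Write $\chi$ and $\chi'$ for the exponents of $(f,\mu)$ and $(f',\mu')$, and fix a small $\eps>0$. Countably many arcs suffice in (H2). So there are a set $S$ of positive measure, a compact arc $I\subset\CW^u$ and disjoint compact arcs $J,\tilde J\subset\CW^s$ with the following properties:
\begin{itemize}
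\item $S$ and $h(S)$ lie in Pesin blocks;
\item for $x\in S$, the arc $I$ crosses $\CW^s_\loc(x)$ transversally at a point $x^+$ satisfying \eqref{eq:stable};
\item for $x\in S$, the arcs $J$ and $\tilde J$ cross $\CW^u_\loc(x)$ transversally, the first at a point $x^-$ with $h(x^-)\in\CW^u_\loc(h(x))$.
\end{itemize}
Let $x,f^nx\in S$ with $n$ large. The graph transform in Pesin charts yields transverse homoclinic points $z,\tilde z\in I$ with $f^nz\in J$ and $f^n\tilde z\in\tilde J$, such that
\begin{equation}\label{eq:close}
d(z,x^+),\ d(\tilde z,x^+),\ d\big(f^nz,(f^nx)^-\big)\le Ce^{-(\chi-\eps)n}.
\end{equation}
Since $h^u$ and $h^s$ are smooth on $I$ and $J$, the images of these points satisfy \eqref{eq:close} with another constant.

If $\chi'<\chi$ and $\eps$ is small, then by \eqref{eq:stable} the $n$-th iterates of $h(z)$ and $h(\tilde z)$ are exponentially close. However, they lie on the disjoint compact arcs $h(J)$ and $h(\tilde J)$. Thus $\chi'\ge\chi$, and by symmetry $\chi'=\chi$.

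Next, let $\psi=\tau-\tau'\circ h$, and denote its Birkhoff sums by $\psi_n$. As $I$ and $J$ are fixed, the sum of $\tau$ over the first $n$ iterates of $z$ differs by a bounded amount from the action of a triple representing $z$. The same triple serves for $h(z)$. By Proposition \ref{prop:tangle}, $\psi_n(z)$ is bounded.

By \eqref{eq:close}, the orbit of $z$ is exponentially close to that of $x^+$ during the first $n/2$ steps, and to the backward orbit of $(f^nx)^-$ during the rest. Since $\chi'=\chi$, this is also true for the images under $h$. Together with \eqref{eq:stable} and its unstable version, this shows that $\psi_n(x)-\psi_n(z)$ is bounded.

Therefore the cocycle induced by $\psi$ on $S$ has bounded sums. It is then a coboundary, with transfer function given, up to sign, by the upper limit of the sums. Hence $\psi$ is a measurable coboundary. It follows that the two suspension flows are isomorphic and have the same mean return time. This proves (i) and (ii).

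\step{Step 5: Volume.}
A hyperbolic ergodic measure of an area-preserving surface diffeomorphism is absolutely continuous if and only if its entropy equals its positive exponent, \cite{BP, Le}. Thus $\mu$ and $\mu'$ are absolutely continuous simultaneously. In that case they are the normalized area on invariant sets $\Omega$ and $\Omega'$.

Let $x$ be a typical point which is a Lebesgue density point of a Pesin block in $\Omega$. The leaves through this block, approximated as in (H2), give quadrilaterals $R$ of bounded eccentricity shrinking to $x$. Then $\mu(R)/\area(R)\to1/\area(\Omega)$.

The curve $h(\partial R)$ bounds a small disk $R'$ disjoint from $p'$. Apply (a) with $y$ a point of the orbit $p$. We see that $h(R\cap\CW^u)\subset R'$, and so $\mu(R)\le\mu'(R')$. By Stokes' formula, $\area(R)$ is, up to sign, the alternating sum of the actions of four triples representing the corners. Hence $\area(R')=\area(R)$, and
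$$
\mu(R)\le\mu'(R')\le\area(R)/\area(\Omega').
$$
Thus $\area(\Omega')\le\area(\Omega)$, and equality holds by symmetry. Multiplying by the mean return time gives (iii).

\step{Step 6: Assembling the classes.}
By (H1) and Proposition \ref{prop:exist}, every ergodic measure of positive entropy, on either side, is related to a member of a good pair. It remains to show that, for good pairs $(p,p')$ and $(q,q')$, the saddles $p$ and $q$ are related if and only if $p'$ and $q'$ are.

Let $(w,w')$ be matched, with $w\ne p$ related to $p$. Let $Q'$ be a small Fried rectangle around one point of $w'$, avoiding $p'$ and with $c_{Q'}$ disjoint from $w'$. Consider a transverse homoclinic orbit $\zeta$ of $p$ which follows a fixed heteroclinic cycle and makes $a$ turns around $w$. By \eqref{eq:Z},
$$
\#(\zeta'\cap Q')=\lk(\zeta,\kappa c_{Q'})=a+O(1).
$$
This is positive for large $a$, and hence $w'\subset\HC(p')$.

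If $q$ is related to $p$, apply this to the matched pairs provided by Lemma \ref{lem:single} for $(q,q')$. We obtain $\HC(q')\subset\HC(p')$. By (H1), $q'$ is related to $p'$. The converse is symmetric. Choosing one good pair for each class now gives the bijection of Theorem \ref{thm:A}. \hfill\qed

\section{Proof of the Linking Theorem}\label{sec:pf-linking}
We use contact homology over $\Q$ as constructed by Pardon, \cite[Thm.\ 1.1]{Pa}. For non-degenerate forms, that theorem provides the differential, the maps induced by exact cobordisms, and chain homotopies for deformations and compositions. A coefficient of any of these vanishes when the corresponding compactified space of holomorphic curves is empty. By the proof of \cite[Lemma 1.2]{Pa}, a trivial cobordism with an $\R$-invariant almost complex structure induces a triangular isomorphism of chains. Restricted to a short range of periods, these structures give a form of local contact homology; cf.\ \cite{HM}.

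The first three steps are carried out for each $j\in\mathbb N$, and then we let $j\to\infty$.

\step{Step 1: Cells.}
The sets of periods of $\alpha$ and $\alpha'$ are closed and nowhere dense. Fix $N_j\ge j$ outside these sets. The space of closed orbits of $\alpha$ with period less than $N_j$ is compact, and the period is constant on each of its components.

The function $\lk$ is constant on the product of any two components. Indeed, if they are not both points, then pairs of disjoint orbits are dense in the product, so the continuous function $\lk$ is integer-valued there. We can therefore partition the space into finitely many open and closed \emph{cells} so that $\lk$ varies by less than $1/j$ on every product of cells. We arrange that each hyperbolic closed orbit, simple or not, is a cell by itself for large $j$. Do the same for $\alpha'$, and fix compatible complex structures on the contact planes.

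For a small perturbation of $\alpha$, every closed orbit in this range of periods is close to a unique cell, and we say that it belongs to that cell. There is $\sigma>0$ such that, for all small perturbations, the two ends of a holomorphic cylinder in the symplectization belong to the same cell whenever their periods differ by less than $\sigma$. This is the standard property of cylinders of small area, \cite{HWZ}. No plane can bubble off, so the gradient is bounded. As the area tends to zero, all loops of the cylinder are then uniformly close to closed orbits, and by connectedness they are close to a single cell.

Cover the periods of both forms below $N_j$ by finitely many disjoint intervals, called \emph{windows}, whose endpoints are not periods. Take them shorter than $\sigma$, than $1/j$, and than half of the least period of either form. Subdivide the cells according to the windows.

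\step{Step 2: Cobordism maps.}
Identify the interiors of $W$ and $W'$. Each is exhausted by rescalings of the corresponding domain. So, for any $\eps>0$, there are four nested hypersurfaces which, from the outside in, are copies of $M$, $M'$, $M$, $M'$ with contact forms rescaled by factors in $(1-\eps,1)$. They bound three exact cobordisms, and the union of two consecutive ones is a trivial cobordism.

Take $\eps$ small, depending on the windows. Then replace $W$ and $W'$ by much smaller non-degenerate perturbations, so that in particular $\lk$ stays within $2/j$ of its values on the cells.

Consider a holomorphic building in any of these cobordisms, their compositions, or the associated homotopies. Assume that it has one positive and one negative end, both in the same window. By Stokes' formula it contains no plane, for a plane would use up almost a full least period. So it is a chain of cylinders, and all intermediate orbits lie in that window.

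Hence the counts of cylinders within a window satisfy the usual identities by themselves. By Step 1, the resulting complex splits over the cells $\CC$. Denote the homology of a summand by $H(\CC)$. It is $\Z/2$-graded, and it is one-dimensional when $\CC$ is a single saddle.

From the outside in, the three cobordisms induce graded maps $F_0$, $G$, $F$ between $\bigoplus H(\CC)$ and $\bigoplus H(\CC')$. The compositions $GF_0$ and $FG$ are isomorphisms preserving each summand. Thus $G$ is invertible, and $G^{-1}$ has the same non-zero blocks as $F$.

Call cells $\CC$ and $\CC'$ \emph{partners} if both the block of $F$ from $\CC$ to $\CC'$ and the block of $G$ from $\CC'$ to $\CC$ are non-zero. Every cell with non-zero homology has a partner, lying in the same window. A non-zero block yields a broken cylinder whose symplectization levels stay in the cells. Hence it yields a holomorphic cylinder in the cobordism with ends in the two cells.

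The lowest window of $\alpha$ contains a cell with non-zero homology. To see this, use Theorem \ref{thm:section} to embed the perturbed domain in an irrational ellipsoid whose shortest orbit has period below the top of this window. Place a small translated rescaling of the ellipsoid inside the domain. The cobordism between the two ellipsoids induces an isomorphism in contact homology. So the class of the shortest orbit maps to a class of $\alpha$ which is not a multiple of the unit. This class is represented in the subcomplex spanned by the unit and the orbits in the lowest window. Therefore the complex of that window is not acyclic.

\step{Step 3: Linking numbers decrease.}
The three cobordisms have the homology of $S^3\times[0,1]$. Consider two holomorphic cylinders with distinct images in one of them, going from $\gamma_1^+$ and $\gamma_2^+$ to $\gamma_1^-$ and $\gamma_2^-$. Their intersection number is non-negative. It equals the linking number of their slices near $+\infty$ minus that near $-\infty$.

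If the ends are disjoint, the slices link as the ends do. If two ends cover the same simple orbit $\gamma$ with multiplicities $a$ and $b$, the asymptotic winding estimates apply; see \cite[Sect.\ 5]{Hu14} and \cite{Si}. They show that the linking number of the slices is at most $ab\lk(\gamma,\gamma)$ at $+\infty$ and at least $ab\lk(\gamma,\gamma)$ at $-\infty$. In all cases,
\begin{equation}\label{eq:monotone}
\lk(\gamma_1^+,\gamma_2^+)\ge\lk(\gamma_1^-,\gamma_2^-).
\end{equation}

\step{Step 4: Proof of (L1), (L2) and (L4).}
For each saddle of either form and all large $j$, choose a partner of its cell. Choose also a cell with non-zero homology in the lowest window of $\alpha$, and a partner of it. For each of these choices, fix a cylinder in the third cobordism joining the two cells. By a diagonal argument, we may assume that the ends of each cylinder converge as $j\to\infty$. The limits define $\iota$, $\kappa$ and $(B,B')$.

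Property (L1) is clear, and $B$ is a systole. Hence the least period of $\alpha'$ does not exceed that of $\alpha$. By symmetry the two are equal, and so $B'$ is a systole.

Take two pairs as in (L2). On one of the sides, one orbit is a saddle and the other is disjoint from it. The iterates of a saddle are cells by themselves. So, for large $j$, the two cylinders have distinct images in both the second and the third cobordism. These cobordisms go in opposite directions. Applying \eqref{eq:monotone} in both and letting $j\to\infty$, we obtain (L2).

In the situation of (L4), the ends of the cylinders in the third cobordism eventually form links isotopic to $\bigcup\gamma_i$ and $\bigcup\iota\gamma_i$. By (L2), the intersection numbers of distinct cylinders vanish. By positivity of intersections, the cylinders are disjoint. Truncating and slightly perturbing them gives the required annuli.

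\step{Step 5: Proof of (L3).}
The periods of the orbits in $\CP_v$ and $\CP'_v$ are bounded in terms of $v_0$. In a bounded range of periods, the vector $v(w)=(\lk(w,\gamma_i))_i$ is continuous and takes finitely many values. So for large $j$ it is constant on the cells in this range, and the same holds for $\alpha'$.

Suppose that the block of $F$ from $\CC$ to $\CC'$ is non-zero and that one of the two cells has vector $v$. The orbits in that cell are simple and longer than the $\gamma_i$. Hence the resulting cylinder has image different from those of the cylinders belonging to the pairs $(\gamma_i,\gamma_i')$. For large $j$, \eqref{eq:monotone} gives $v(\CC)\ge v(\CC')$ in every coordinate. Similarly, a non-zero block of $G$ from $\CC'$ to $\CC$ gives $v(\CC')\ge v(\CC)$.

Thus a composition of two blocks which starts and ends at cells with vector $v$ can only pass through such a cell. It follows that the components of $G$ and $G^{-1}$ between
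$$
\bigoplus_{v(\CC)=v}H(\CC)\quad\text{and}\quad\bigoplus_{v(\CC')=v}H(\CC')
$$
are inverse to each other. These two spaces therefore have the same Euler characteristic. All orbits involved are simple, so the Euler characteristic is the sum of $\operatorname{sign}\det(I-P)$ over the perturbed orbits, where $P$ is the linearized return map. Multiplied by $v_0$, this is the fixed point index in (L3). \hfill\qed

\end{document}
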